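\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym,theorem,hyperref}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\hull}{hull}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\even}{{\mathrm{even}}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Gm}{{\mathbb G_m}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\rr}{\mathfrak r}
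\newcommand{\qed}{\unskip\nobreak\hfill\hbox{ $\Box$}}

\newtheorem{Proposition}[subsection]{Proposition}
\newtheorem{Theorem}[subsection]{Theorem}
\newtheorem{Lemma}[subsection]{Lemma}
\newtheorem{Corollary}[subsection]{Corollary}
\theorembodyfont{\normalfont}
\newtheorem{Remark}[subsection]{Remark}
\newtheorem{Example}[subsection]{Example}
\newtheorem{Definition}[subsection]{Definition}
\newtheorem{Notation}[subsection]{Notation}

\begin{document}
\title{Steinberg modules and cohomological finite generation
over a noetherian base ring}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\sloppy

\begin{abstract}
Let $G$ be a flat affine group scheme of finite type over a noetherian ring
$k$. We show that $H^*(G,A)$ is finitely generated for all finitely generated
commutative $G$-algebras $A$ if and only if $A^G$ is finitely generated for
all such $A$. In particular, reductive group schemes have finitely generated
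cohomology algebras over any noetherian base. This answers a question of
Franjou and van der Kallen. The key is a form of the Srinivas--van der Kallen
theorem with no filtration hypothesis on the algebra: every noetherian
equivariant module acquires a good Grosshans filtration when tensored twice
with a suitable module of Steinberg type.
\end{abstract}

\section{Introduction}
Let $k$ be a commutative noetherian ring and $G$ a flat affine group scheme of
finite type over $k$. In this paper a \emph{$G$-algebra} is a finitely
generated commutative $k$-algebra $A$ with a rational action of $G$ by algebra
automorphisms. An \emph{$AG$-module} is a finitely generated $A$-module with a
compatible $G$-action. The group scheme has property (FG) if $A^G$ is a
finitely generated $k$-algebra for every $G$-algebra $A$. It has property
(CFG) if the same holds for the whole rational cohomology algebra $H^*(G,A)$.

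Srinivas and van der Kallen \cite[Theorem 1.1]{SvdK} treated $\GL_N$ and
$\SL_N$ over an algebraically closed field of positive characteristic. They
showed that if $A$ has a good filtration, then every $AG$-module has finite
good filtration dimension and noetherian cohomology over $A^G$. Using this,
Touz\'e and van der Kallen \cite{TvdK} proved (CFG) for reductive groups over
a field. Franjou and van der Kallen \cite{FvdK} then asked whether Chevalley
groups have (CFG) over every noetherian ring, for instance over $\Z$.

Van der Kallen \cite{family} extended the theorem of \cite{SvdK} to such
rings. For reductive $G$ he deduced that each single $H^i(G,A)$ is noetherian
over $A^G$, and that (CFG) holds if $k$ contains a finite ring. He also reduced
the question to bounding the $\Z$-torsion in $H^*(G,A)$. Over general $k$ he
proved (CFG) for $\SL_2$ \cite{SL2} and for finite flat group schemes
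\cite{finite}. Lau \cite[Proposition 6.5]{Lau} has extended the latter result
to finite flat groupoids. To our knowledge the question was still open for
$\GL_N$ over $\Z$.

We answer it, and determine all $G$ that have (CFG). Power reductivity is
recalled in section \ref{recollections}.

\begin{Theorem}\label{main}
For a flat affine group scheme $G$ of finite type over a noetherian ring $k$
the following are equivalent:
\begin{enumerate}
\item $G$ has (FG),
\item $G$ is power reductive,
\item $G$ has (CFG).
\end{enumerate}
If they hold, then $H^*(G,M)$ is a noetherian $H^*(G,A)$-module for every
$G$-algebra $A$ and every $AG$-module $M$.
\end{Theorem}

The new input is a vanishing theorem. Let $G$ be a simply connected semisimple
Chevalley group and put $S_n=\nabla((n-1)\rho)$ for $n\geq1$. If $n$ is a power
of a prime $p$, then $S_n$ reduces modulo $p$ to a Steinberg module.

\begin{Theorem}\label{mainSt}
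Let $k$ be noetherian, $A$ any $G$-algebra and $M$ any $AG$-module. There is
an $n_0\geq1$ such that $M\otimes S_n\otimes S_n$ has a good Grosshans
filtration for every positive multiple $n$ of $n_0$.
\end{Theorem}

Over a field the conclusion means having a good filtration. For $G=\SL_N$ and
$A$ with good Grosshans filtration, this is \cite[Proposition 1.4]{family}.
The theorem of \cite{SvdK} now takes the following form, in which the
hypothesis on $A$ is necessary as well as sufficient. It also provides the
noetherian resolutions in all Dynkin types that were left open in
\cite[Remark 1.3]{family}.

\begin{Corollary}\label{mainres}
With $G$, $k$, $A$ as in Theorem \ref{mainSt}, the following are equivalent:
\begin{enumerate}
\item $A$ has finite good filtration dimension,
\item every $AG$-module $M$ has a finite resolution
$0\to M\to N_0\to\cdots\to N_d\to0$ by $AG$-modules with good Grosshans
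filtration.
\end{enumerate}
In that case $\bigoplus_iH^i(G,M)$ is a noetherian $A^G$-module.
\end{Corollary}

A group scheme as in Theorem \ref{main} need not embed into any $\GL_N$. We get
around this by working with the stack $[\Spec A/G]$, and the argument then
proves more.

\begin{Theorem}\label{mainstack}
Let $\cX$ be an algebraic stack of finite type over a noetherian ring $k$, with
affine diagonal, and adequately affine in the sense of Alper \cite{Alper}. Then
$H^*(\cX,\cO)$ is a finitely generated $k$-algebra, and $H^*(\cX,\cF)$ is a
noetherian module over it for every coherent sheaf $\cF$.
\end{Theorem}

The method is as follows. In characteristic $p$ the Grosshans graded module
$\gr M$ is finite over a Frobenius twist of an algebra with good filtration.
In \cite{cohGrosshans} and \cite{SvdK} this fact is combined with the
Friedlander--Suslin theorem \cite{FS} on the cohomology of Frobenius kernels.
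We kill that cohomology with a Steinberg module instead, and use a second,
twisted, Steinberg factor on what remains. Both factors fit into one $S_n$,
which is defined over $\Z$. This bounds the torsion, and (CFG) for $\GL_N$
follows from van der Kallen's criterion. Thus we depend on \cite{FS},
\cite{TvdK}, \cite{family} and do not reprove them. Killing the cohomology of a
module with bounded weights by $\St\otimes\St$ is a classical device, see
\cite{CPSvdK} and \cite[section 3]{FvdK}.

The same vanishing theorem removes the obstructions to writing $\cX$ as
$[\Spec B/\GL_N]$ over a complete local ring. Here we follow the pattern used
by Alper, Hall and Rydh \cite{AHR} for linearly reductive stabilizers. That
Steinberg modules might help with such problems was suggested by Alper and
Halpern-Leistner \cite[after Conjecture 6.15]{intrinsic}. Finally, a Nakayama
argument leads from the local rings of $k$ to $k$ itself.

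\section{Recollections and conventions}\label{recollections}
Our general reference is \cite{Jantzen}. Base rings are noetherian. A flat
affine group scheme $G$ is \emph{power reductive} if, for every equivariant
surjection $A\to B$ of commutative algebras, every element of $B^G$ has a power
in the image of $A^G$. By \cite[section 2]{FvdK} this agrees with the
definition given there. It implies that $A^G$ is finitely generated and that
$M^G$ is noetherian over $A^G$, for every $G$-algebra $A$ and $AG$-module $M$.
Split reductive groups are power reductive. We refer to these facts
\cite[Theorems 8, 9, 12]{FvdK} as \emph{invariant theory}. Finiteness
statements pass from algebras to modules by means of the square zero extension
$A\ltimes M$.

Now let $G$ be a simply connected semisimple Chevalley group over $\Z$. Let $U$
be the unipotent radical of a Borel subgroup and $\rho$ the sum of the
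fundamental weights. A $G$-module over $k$ may be viewed as one over $\Z$
without changing its cohomology. Tensor products of modules are over $\Z$
unless indicated otherwise. A \emph{lattice} is a $G$-module that is free of
finite rank over $\Z$, and $Y^\#$ denotes the dual of a lattice $Y$. The
costandard modules $\nabla(\lambda)$ are lattices. Their direct sum is the
finitely generated algebra $\Z[G/U]$.

\begin{Definition}
A $G$-module $V$ is \emph{acyclic} if $H^i(G,V)=0$ for all $i>0$. It is
\emph{good} if $V\otimes\Z[G/U]$ is acyclic. It has \emph{good filtration
dimension at most $d$} if $H^i(G,V\otimes\Z[G/U])=0$ for all $i>d$.
\end{Definition}

Being good is the same as having a good Grosshans filtration
\cite[Proposition 28]{FvdK}. That is, the embedding of the Grosshans graded
module $\gr V$ into its hull $\hull_\nabla(\gr V)$ is an isomorphism. The hull
itself is always good. Good modules are acyclic. If $V$ is good, then so is
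$V\otimes\nabla(\lambda)$, by \cite[II.4.21, B.9]{Jantzen}. The Grosshans
filtration $0\subseteq V_{\leq0}\subseteq V_{\leq1}\subseteq\cdots$ is
exhaustive. So if $Y$ is a lattice and $\gr V\otimes Y$ is acyclic, then
$V\otimes Y$ is acyclic.

We shall use the following known results.

\begin{Theorem}\label{known}
Let $A$ be a $G$-algebra over $k$ and $M$ an $AG$-module.
\begin{enumerate}
\item The algebras $\gr A$ and $\hull_\nabla(\gr A)$ are finitely generated,
and $\gr M$ is a noetherian $\gr A$-module. There is an integer $m>0$ with
$m\hull_\nabla(\gr M)\subseteq\gr M$, so that $M[1/m]$ is good.
\item If $k=\F_p$, there is an $r$ such that $x^{p^r}\in\gr A$ for all
$x\in\hull_\nabla(\gr A)$.
\item If $G=\SL_N$ and $A$ is good, then $M\otimes S_n\otimes S_n$ is good for
all large $n$.
\item Each $H^i(G,M)$ is a noetherian $A^G$-module. This also holds for
$G=\GL_N$.
\item For $G=\GL_N$, the $k$-algebra $H^*(G,A)$ is finitely generated provided
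some positive integer annihilates its torsion subgroup.
\end{enumerate}
\end{Theorem}
Part 1 is \cite[section 5, Theorems 30, 32]{FvdK}, applied to $A$ and
$A\ltimes M$. Part 2 is Mathieu's lemma \cite[3.4]{Mathieu},
\cite[Lemma 2.3]{cohGrosshans}, applied to finitely many generators of the hull.
Parts 3, 4 and 5 are found in Proposition 1.4, section 10 and Theorem 10.5 of
\cite{family} respectively.

Over $\F_p$ we write $G_r$ for the $r$-th Frobenius kernel and $V^{(r)}$ for
the $r$-th Frobenius twist. The Steinberg module $\St_r=S_{p^r}\otimes\F_p$ is
self-dual, it is injective as a $G_r$-module, and
\begin{equation}\label{AH}
S_{p^rl}\otimes\F_p\cong\St_r\otimes(S_l\otimes\F_p)^{(r)}\qquad(l\geq1).
\end{equation}
See \cite[II.3.18, II.3.19, II.10.2]{Jantzen}.

\section{Steinberg modules in characteristic $p$}
In this section $k$ is a noetherian $\F_p$-algebra. We regard all modules as
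representations of $G$ over $\F_p$, and write $S_n$ also for $S_n\otimes\F_p$.

\begin{Proposition}\label{charp}
Let $A$ be a $G$-algebra and $M$ an $AG$-module. There is a power $q$ of $p$
such that $M\otimes S_n\otimes S_n$ is acyclic whenever $q$ divides $n$.
\end{Proposition}

We begin with the essential case.

\begin{Lemma}\label{charpSL}
The proposition holds for $G=\SL_N$.
\end{Lemma}

\paragraph{Proof}
Choose a $G$-submodule $V$ of $A$ that is finite dimensional over $\F_p$ and
generates $A$ as a $k$-algebra. Put $P=\Sym_{\F_p}(V)$. We may replace $A$ by
$k\otimes P$. Then $\gr M$ is a noetherian module over $\gr A=k\otimes\gr P$.

Put $C=\hull_\nabla(\gr P)$ and choose $r$ for $P$ as in \ref{known}(2). The
map $x\mapsto x^{p^r}$ is a homomorphism of $G$-algebras $C^{(r)}\to\gr P$. It
is finite, because $\gr P\subseteq C$ and $C$ is finite over its noetherian
subring of $p^r$-th powers. So $\gr M$ is a noetherian module over
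$k\otimes C^{(r)}$, an algebra on which $G_r$ acts trivially. The
$G_r$-invariants in $\gr M\otimes\St_r\otimes\St_r$ form a
$k\otimes C^{(r)}$-submodule, which is again noetherian. Undoing the twist, we
may write
$$(\gr M\otimes\St_r\otimes\St_r)^{G_r}=W^{(r)},$$
where $W$ is a $(k\otimes C)G$-module.

Let $n=p^rl$. By (\ref{AH}),
$$\gr M\otimes S_n\otimes S_n\cong
\gr M\otimes\St_r\otimes\St_r\otimes(S_l\otimes S_l)^{(r)}.$$
This module is injective for $G_r$, and its $G_r$-invariants are
$(W\otimes S_l\otimes S_l)^{(r)}$. The Hochschild--Serre spectral sequence for
$G_r$ in $G$ therefore collapses to
$$H^i(G,\gr M\otimes S_n\otimes S_n)\cong H^i(G,W\otimes S_l\otimes S_l).$$
The algebra $k\otimes C$ is good and $W$ does not depend on $l$. So by
\ref{known}(3) there is an $s$ such that the right hand side vanishes for all
$i>0$ and all $l\geq p^s$. For these $l$ the module $M\otimes S_n\otimes S_n$
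is acyclic too. Take $q=p^{r+s}$.\qed

\paragraph{End of proof of Proposition \ref{charp}}
Embed $G$ as a closed subgroup of some $\SL_N$ over $\F_p$. The quotient is
affine, so $\ind=\ind_G^{\SL_N}$ is exact and
$H^*(G,V)=H^*(\SL_N,\ind V)$ \cite[I.5.13, I.4.6]{Jantzen}. By invariant theory
$\ind(M\otimes\Z[G/U])$ is a noetherian module over the finitely generated
algebra $\ind(A\otimes\Z[G/U])$. Lemma \ref{charpSL} and the tensor identity
now give a Steinberg module $E$ of $\SL_N$ such that $M\otimes E\otimes E$ is a
good $G$-module.

Let $K$ be the kernel of the self-duality pairing $E\otimes E\to\F_p$. Take $r$
so large that $\mu+(p^r-1)\rho$ is dominant for every weight $\mu$ of the
$G$-module $K$. By Kempf vanishing $K\otimes\St_r$ has a good filtration, so
$H^1(G,K\otimes\St_r\otimes\St_r)=0$. Therefore
$$0\to K\otimes\St_r\to E\otimes E\otimes\St_r\to\St_r\to0$$
splits over $G$. If $p^r$ divides $n$, it follows from (\ref{AH}) that $S_n$ is
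a direct summand of $E\otimes E\otimes S_n$. Then $M\otimes S_n\otimes S_n$ is a
direct summand of the good module
$M\otimes E\otimes E\otimes S_n\otimes S_n$.\qed

\begin{Example}
Unlike in \ref{known}(3), it is not enough in Theorem \ref{mainSt} to take $n$
large. Let $G\neq1$ and $M=A=\F_p[G/G_1]$. Suppose $A\otimes S_n\otimes S_n$ is
good. Then $H^i(G_1,S_n\otimes S_n\otimes\nabla(\lambda))=0$ for all $i>0$ and
all dominant $\lambda$. Every simple $G_1$-module extends to $G$, and then has
a finite resolution by modules with good filtration \cite{FP}. So
$S_n\otimes S_n$ has finite injective dimension over $G_1$ and is thus
projective. Its dimension $n^{2\dim U}$ must then be divisible by $p$.
\end{Example}

\section{Bounded torsion}
Let $k$ again be any noetherian ring. We say that a statement holds for
\emph{sufficiently divisible} $n$ if it holds for all positive multiples of
some positive integer.

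\begin{Proposition}\label{acyclic}
Let $A$ be a $G$-algebra and $M$ an $AG$-module. Then
$M\otimes S_n\otimes S_n$ is acyclic for sufficiently divisible $n$.
\end{Proposition}

\paragraph{Proof}
The $AG$-modules for which this is true form a class closed under extensions.
By Proposition \ref{charp} the class contains the modules killed by a prime,
hence those killed by a positive integer. The torsion submodule of $M$ is of
this kind, as $M$ is noetherian. So we may assume that $M$ is torsion free over
$\Z$.

Choose $m$ as in \ref{known}(1) and put $X=M\otimes S_n\otimes S_n$. Let $i>0$.
As $X[1/m]$ is good, each element of $H^i(G,X)$ is killed by a power of $m$. By
\ref{known}(4) a single power kills all of $H^i(G,X)$. On the other hand $M/mM$
lies in our class, so $X/mX$ is acyclic for sufficiently divisible $n$. For such
$n$, multiplication by $m$ is surjective on $H^i(G,X)$. Hence $H^i(G,X)=0$.\qed

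\begin{Notation}\label{iota}
The module $S_n\otimes\Q$ is absolutely irreducible and self-dual. So the
invariants in $S_n\otimes S_n$ form a saturated subgroup of rank one. A
generator defines a $G$-map $\iota_n:\Z\to S_n\otimes S_n$ that splits as a map
of abelian groups.
\end{Notation}

\begin{Corollary}\label{torsion}
For each $AG$-module $M$ there is an integer $d>0$ that annihilates $H^i(G,M)$
for all $i>0$.
\end{Corollary}

\paragraph{Proof}
Take $n$ with $M\otimes S_n\otimes S_n$ acyclic. Over $\Q$ the map $\iota_n$ has
an equivariant retraction. Clearing denominators, we get a $G$-map
$S_n\otimes S_n\to\Z$ whose composite with $\iota_n$ is an integer $d>0$. So
multiplication by $d$ on $M$ factors through an acyclic module.\qed

\begin{Corollary}\label{GLN}
Over any noetherian ring $\GL_N$ has (CFG), and $H^*(\GL_N,M)$ is noetherian
over $H^*(\GL_N,A)$ for every $A\GL_N$-module $M$.
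\end{Corollary}

\paragraph{Proof}
We have $H^i(\GL_N,A)=H^i(\SL_N,A)^{\Gm}$, so one positive integer kills the
cohomology in all positive degrees. The torsion in degree zero is an ideal in a
noetherian ring, so it is bounded as well. Apply \ref{known}(5). For modules
use $A\ltimes M$.\qed

\begin{Remark}
This already answers the question of \cite{FvdK}. A Chevalley group $G$ embeds
into some $\GL_N$ with affine quotient, and then
$H^*(G,A)=H^*(\GL_N,\ind_G^{\GL_N}A)$, where the induced algebra is finitely
generated by invariant theory. Any reductive group scheme reduces to this case
by faithfully flat descent. Sections \ref{stacks}--\ref{spread} are needed only
for more general group schemes and for stacks.
\end{Remark}

In those sections the next lemma is our substitute for linear reductivity.

\begin{Lemma}\label{lift}
Let $G=\GL_N$, let $A$ be a $G$-algebra and $M$ an $AG$-module. Given finitely
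many elements of a $G$-module $V$, there are a lattice $Y$ and a $G$-map
$Y\to V$ whose image contains them, such that $Y^\#\otimes M$ is acyclic.
Consequently $\Hom_G(Y,-)$ preserves every surjection of $G$-modules whose
kernel is a direct summand of the $G$-module $M$.
\end{Lemma}

\paragraph{Proof}
The elements lie in a $G$-submodule that is finitely generated over $\Z$. Such
a module is a quotient of a lattice $Y_0$ \cite[section 2.2]{Serre}. Extend the
action on $Q=S_n\otimes S_n$ from $\SL_N$ to $\GL_N$, twisting by a power of the
determinant so that $\iota_n$ is equivariant. By Proposition \ref{acyclic} we
may choose $n$ such that $Y_0^\#\otimes M\otimes Q$ is acyclic for $\SL_N$,
hence for $\GL_N$. Put $Y=Y_0\otimes Q^\#$. The dual of $\iota_n$ maps $Y$ onto
$Y_0$.\qed

\section{Adequate stacks and completion}\label{stacks}
Following \cite{Alper}, an algebraic stack is \emph{adequately affine} if, for
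every surjection of quasi-coherent algebras on it, every global section of the
target has a power that lifts.

\begin{Definition}
We call a stack $\cX$ over $k$ \emph{adequate} if it is algebraic, of finite
type over $k$, adequately affine, and has affine diagonal.
\end{Definition}

The basic example is $[\Spec A/G]$, with $G$ power reductive of finite type and
$A$ a $G$-algebra. Its coherent sheaves are the $AG$-modules, and their sheaf
cohomology is rational cohomology. In general the cohomology of a
quasi-coherent sheaf on an adequate stack is computed by the \v Cech complex of
a smooth affine cover. So it commutes with flat base change in $k$.

\begin{Proposition}[Alper]\label{Alper}
Let $\cX$ be adequate over $k$.
\begin{enumerate}
\item Stacks affine and of finite type over $\cX$ are adequate, and so are the
base changes of $\cX$ to noetherian $k$-algebras. If $\cX$ is an algebraic
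space, then it is an affine scheme.
\item The $k$-algebra $H^0(\cX,\cO)$ is finitely generated, and $H^0(\cX,\cF)$
is noetherian over it for coherent $\cF$.
\item The map $\cX\to\Spec H^0(\cX,\cO)$ is surjective. If $H^0(\cX,\cO)$ is
local, then $\cX$ has a unique closed point. This point lies over the maximal
ideal and belongs to every nonempty closed subset of $\cX$.
\end{enumerate}
\end{Proposition}
See the Main Theorem and section 4 of \cite{Alper}. In the local case of part
3, a coherent sheaf that vanishes at the closed point is therefore zero, and an
open substack containing that point is all of $\cX$.

\begin{Lemma}\label{Rees}
Let $\cX$ be adequate, with $k=H^0(\cX,\cO)$ local with maximal ideal $\m$. Let
$\cI\neq\cO$ be a coherent ideal and $\cF$ a coherent sheaf. Suppose that
$\bigoplus_{j\geq0}H^i(\cX,\cI^j\cF)$ is noetherian over
$R=\bigoplus_{j\geq0}H^0(\cX,\cI^j)$, as is always the case for $i=0$. Given $j$
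and $b$, the image of $H^i(\cX,\cI^l\cF)$ in $H^i(\cX,\cI^j\cF)$ lies in
$\m^bH^i(\cX,\cI^j\cF)$ for $l\gg0$.
\end{Lemma}

\paragraph{Proof}
Apply \ref{Alper}(2) to the relative spectrum of the Rees algebra
$\bigoplus_j\cI^j$. This gives the claim about $i=0$. It also shows that $R$ is
generated over $k$ by finitely many homogeneous elements of positive degree. As
functions on $\cX$ these lie in $\m$. For $l$ large, each element of degree $l$
in our module is a sum of terms $a_1\cdots a_by$, with the $a_s$ among these
generators and $y$ homogeneous of degree at least $j$.\qed

\medskip
The next proposition is a coherent completeness theorem of the kind conjectured
in \cite{AHL}. For such results see \cite[Theorem 4.4.6]{BMK} and also
\cite[Theorem 3.2.4]{ACHTW}. We claim no priority, but Lemma \ref{lift} gives a
short proof of the form we need.

\begin{Proposition}\label{complete}
Let $G=\GL_N$. Let $D$ be a $G$-algebra over a complete local ring $\Lambda$,
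with $D^G=\Lambda$. Let $J\neq D$ be a $G$-stable ideal containing the maximal
ideal of $\Lambda$.
\begin{enumerate}
\item For every $DG$-module $M$ one has $M^G=\varprojlim_j(M/J^jM)^G$.
\item The functor $M\mapsto(M/J^{j+1}M)_{j\geq0}$ is an equivalence from
$DG$-modules to systems $(M_j)_{j\geq0}$ of $(D/J^{j+1})G$-modules with
identifications $M_{j+1}/J^{j+1}M_{j+1}=M_j$.
\end{enumerate}
\end{Proposition}

\paragraph{Proof}
By \ref{known}(4) for the Rees algebra, Lemma \ref{Rees} applies to
$[\Spec D/G]$ for every $i$. With $i=0$ it shows that the $(J^jM)^G$ define the
adic topology on the finite $\Lambda$-module $M^G$. Thus
$M^G=\varprojlim M^G/(J^jM)^G$. With $i=1$ and Krull's intersection theorem it
shows that $\varprojlim H^1(G,J^jM)=0$. Part 1 follows by taking the limit of
the exact sequences
$$0\to M^G/(J^jM)^G\to(M/J^jM)^G\to H^1(G,J^jM).$$

Every $DG$-module has a presentation by modules $D\otimes Y$ with $Y$ a lattice.
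So part 1 implies that the functor is fully faithful.

Now let a system $(M_j)$ be given. Then $\bigoplus_jJ^jM_j$ is a noetherian
module over $\gr_JD=\bigoplus_jJ^j/J^{j+1}$, and $J^jM_j$ is the kernel of
$M_j\to M_{j-1}$. By Lemma \ref{lift} there is a map from a lattice $Y$ to $M_0$
whose image generates $M_0$ and which lifts to compatible $G$-maps $Y\to M_j$.
Put $F=D\otimes Y$. The maps $F/J^{j+1}F\to M_j$ are surjective by Nakayama.
Call their kernels $K_j$, put $K_{-1}=0$, and let $L_j$ be the kernel of
$J^jF/J^{j+1}F\to J^jM_j$. The snake lemma gives exact sequences
$$0\to L_j\to K_j\to K_{j-1}\to0.$$
The $\gr_JD$-module $L=\bigoplus_jL_j$ is noetherian. By Lemma \ref{lift} there
are finitely many maps $Y_a\to L_{j_a}$ from lattices, whose images generate
$L$, such that each $Y_a\to L_{j_a}\subseteq K_{j_a}$ extends to a compatible
system of $G$-maps $Y_a\to K_j$. By part 1 these systems come from maps
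$Y_a\to F$, and these land in $J^{j_a}F$. Let $K\subseteq F$ be the
$D$-submodule generated by their images. The image of $K$ in $F/J^{j+1}F$ lies
in $K_j$ and contains $L_j$. By induction on $j$ it equals $K_j$. So $F/K$
induces the given system.\qed

\section{Presentation over a complete local ring}
In this section $\cX$ is adequate and $k=H^0(\cX,\cO)$ is a complete local ring
with maximal ideal $\m$. Our aim is

\begin{Proposition}\label{presentation}
There are an $N$ and a $\GL_N$-algebra $B$ over $k$ such that
$\cX\cong[\Spec B/\GL_N]$.
\end{Proposition}

\begin{Notation}
Let $x$ be the closed point of $\cX$, and $\cI$ the ideal of the reduced closed
substack $\cX_0$ supported at $x$. Let $\cX_j$ be defined by $\cI^{j+1}$ and put
$\gr_\cI\cO=\bigoplus_j\cI^j/\cI^{j+1}$. The stack $\cX_0$ is the residual gerbe
at $x$ \cite[chapter 11]{LMB}. It is a gerbe over a finite field extension
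$\kappa$ of $k/\m$.
\end{Notation}

\paragraph{Plan}
We first present all the $\cX_j$ compatibly as quotients $[\Spec B_j/\GL_N]$.
Then we assemble the $B_j$ into one finitely generated algebra $B$. Tannaka
duality gives a map $\Spec B\to\cX$, and we check that it is a torsor.

\begin{Lemma}\label{formal}
There is a compatible system of vector bundles $\cE_j$ on the $\cX_j$ whose
frame bundles are affine schemes.
\end{Lemma}

\paragraph{Proof}
Call a vector bundle faithful if the stabilizer group schemes act faithfully on
its fibers. The frame bundle of a faithful bundle on $\cX_j$ is an algebraic
space, so it is an affine scheme by \ref{Alper}(1). Thus we need a faithful
bundle on $\cX_0$ that lifts successively to all $\cX_j$.

Over a finite extension of $\kappa$ the gerbe $\cX_0$ becomes the classifying
stack of an affine group scheme of finite type. Pushing forward a faithful
representation along this finite flat base change gives a faithful bundle on
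$\cX_0$. Adding the inverse of its determinant, we obtain an $\SL_e$-torsor over
$\cX_0$, for some $e$. Its total space is affine, again by \ref{Alper}(1). So
$\cX_0=[\Spec A/\SL_e]$, and $\gr_\cI\cO$ corresponds to a finitely generated
$\SL_e$-algebra $A'$ over $k/\m$.

Let $V$ be the direct sum of the defining and the trivial representation of
$\SL_e$. If $k/\m$ has characteristic $p>0$, use Proposition \ref{charp} to
choose $r$ such that
$$A'\otimes\End(V)\otimes\St_r\otimes\St_r\cong A'\otimes\End(V\otimes\St_r)$$
is acyclic, and let $\cE_0$ be the bundle associated with $V\otimes\St_r$. In
characteristic zero all modules are acyclic, and we let $\cE_0$ be associated
with $V$. In both cases $\cE_0$ is faithful and
$$H^2(\cX_0,\mathcal{E}nd(\cE_0)\otimes_\cO\cI^j/\cI^{j+1})=0\qquad(j\geq1).$$
The obstruction to lifting $\cE_{j-1}$ to $\cX_j$ lies in this group.\qed

\medskip
Let $N$ be the rank of the $\cE_j$ and put $G=\GL_N$. Write $\Spec B_j$ for the
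frame bundle of $\cE_j$. Then $B_j$ is a $G$-algebra over $k$, and
$\cX_j=[\Spec B_j/G]$. Moreover $B_j=B_l/\cI^{j+1}B_l$ for $l\geq j$.

\begin{Lemma}\label{algebraize}
There are a $G$-algebra $B$ over $k$ and a $G$-stable ideal $J$ with compatible
isomorphisms $B/J^{j+1}\cong B_j$, such that $k'=B^G$ is local and finite over
$k$, and its maximal ideal lies in $J$.
\end{Lemma}

\paragraph{Proof}
The kernels of the maps $B_j\to B_{j-1}$ are graded pieces of the finitely
generated algebra $\bigoplus_j\cI^jB_j$. So Lemma \ref{lift} gives a lattice $Y$
and compatible $G$-maps $Y\to B_j$ such that the image generates $B_1$ as a
$k$-algebra. Put $D_0=k\otimes\Sym(Y)$. The ideal $\cI B_j$ is nilpotent and
$D_0\to B_j$ is onto modulo its square. Hence $D_0\to B_j$ is onto.

Let $J_0$ be the kernel of $D_0\to B_0$. As $B_0^G=\kappa$ is a field, finite
over $k$, the ideal $\n=J_0\cap D_0^G$ is maximal. Let $\Lambda$ be the
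$\n$-adic completion of $D_0^G$ and put $D=D_0\otimes_{D_0^G}\Lambda$. Then
$D^G=\Lambda$ by flatness, and $D/J_0^jD=D_0/J_0^j$. By Proposition
\ref{complete} the surjections $D/J_0^{j+1}D\to B_j$ come from a map of
$DG$-modules $D\to B$. Its cokernel vanishes at the closed point of
$[\Spec D/G]$, so it is zero. Thus $B$ is a quotient algebra of $D$. Put
$J=J_0B$.

By invariant theory $k'=B^G$ is finite over $\Lambda$, and each of its elements
has a power in the image of $\Lambda$. So $k'$ is a complete local ring. Its
image in $\kappa$ is a field, so its maximal ideal lies in $J$. The algebra $B$
is finitely generated over $k'$. It remains to show that $k'$ is finite over
$k$.

Filter $k'$ by the ideals $(J^j)^G$. The filtration is separated by
\ref{complete}(1). The map $k\to k'$ sends $H^0(\cX,\cI^j)$, and in particular
$\m^j$, into $(J^j)^G$. So the associated graded of $k'$ is a submodule of
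$H^0(\cX,\gr_\cI\cO)$ over $R=\bigoplus_jH^0(\cX,\cI^j)$. By \ref{Alper}(2) for
the Rees algebra, it is finitely generated. Lift homogeneous generators to
$b_1,\ldots,b_t\in k'$. Given $b\in k'$, successive approximation yields
$a_{sj}\in H^0(\cX,\cI^j)$ with
$$b-\sum_s\Bigl(\sum_{j<l}a_{sj}\Bigr)b_s\in(J^l)^G\qquad\mbox{for all }l.$$
By Lemma \ref{Rees} each series $\sum_ja_{sj}$ converges $\m$-adically to some
$a_s\in k$. By separatedness $b=\sum_sa_sb_s$.\qed

\medskip
Put $\cY=[\Spec B/G]$. We use the Tannaka duality of Hall and Rydh
\cite[Theorem 1.1]{HR}: morphisms from a locally excellent algebraic stack to a
noetherian algebraic stack with affine stabilizers are equivalent, via
pull-back, to right exact symmetric monoidal functors between the categories of
coherent sheaves. Stacks of finite type over our complete local ring are
locally excellent.

A coherent sheaf on $\cX$ restricts to a compatible system of $B_jG$-modules.
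By Proposition \ref{complete}, applied to $B$ and $J$, it therefore defines a
coherent sheaf on $\cY$. This functor is right exact and symmetric monoidal, so
it is the pull-back along a morphism $\cY\to\cX$. It sends
$\cO\to\cO/\cI^{j+1}$ to $B\to B/J^{j+1}$. So the base change of $\cY\to\cX$ to
$\cX_j$ is the given isomorphism $[\Spec B_j/G]\cong\cX_j$. The morphism is one
over $k$, as this can be checked in $k'=\varprojlim B_j^G$.

Since $\cX$ has affine diagonal, $\Spec B\to\cX$ is affine. It corresponds to an
$\cO_\cX$-algebra $\cB$ of finite type with a $G$-action, and it is a $G$-torsor
over every $\cX_j$. Put $\cC=\cB^G$.

\begin{Lemma}\label{finite}
The morphism $\cX'=\Spec_\cX\cC\to\cX$ is finite, and its geometric fiber over
$x$ has just one point.
\end{Lemma}

\paragraph{Proof}
By invariant theory and \ref{Alper}(3), applied over affine charts of $\cX$, the
morphism is of finite type and $\Spec B\to\cX'$ is surjective. The geometric
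fiber of $\Spec B$ over $x$ is a single $G$-orbit. This gives the second claim.

The stack $\cX'$ is adequate and $H^0(\cX',\cO)=k'$ is local. Its closed point
must be the point $x'$ over $x$. The locus where $\cX'\to\cX$ is quasi-finite is
open and contains $x'$, so it is all of $\cX'$. By Zariski's main theorem
\cite[16.5]{LMB}, $\cX'$ is an open substack of $\cX''=\Spec_\cX\cC''$ for some
coherent subalgebra $\cC''$ of $\cC$. Now $\cX''$ is adequate, and
$H^0(\cX'',\cO)$ is local because it lies between $k$ and $k'$. As $\cX''$ is
finite over $\cX$ and $x'$ lies over $x$, the point $x'$ is the closed point of
$\cX''$. Hence $\cX'=\cX''$.\qed

\paragraph{End of proof of Proposition \ref{presentation}}
We must show that $\Spec B\to\cX$ is a $G$-torsor. Let $(\Omega,\rr)$ be the
completed local ring of a smooth chart of $\cX$ at a point over $x$. The
morphism $\Spec\Omega\to\cX$ is flat. It is surjective because every point of
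$\cX$ specializes to $x$. By faithfully flat descent it suffices to show that
the pull-back $B'$ of $\cB$ to $\Omega$ is isomorphic to $\Omega[G]$ as a
$G$-algebra.

By Lemma \ref{finite} the ring $B'^G$ is finite over $\Omega$ and local. Each
$B'/\rr^jB'$ defines a $G$-torsor over $\Omega/\rr^j$. As $G=\GL_N$, there is a
section for $j=1$, and by smoothness it lifts to a compatible system of
sections. These give an $\Omega$-algebra map $B'\to\Omega$. It induces a map of
$G$-algebras $\phi:B'\to\Omega[G]$ that is an isomorphism modulo every $\rr^j$.

The kernel of $\phi$ lies in $\bigcap_j\rr^jB'$. By Krull's theorem it vanishes
at all primes containing $\rr B'$, hence at the closed point of $[\Spec B'/G]$.
So it is zero.

Let $h\in\Omega[G]$. By Lemma \ref{lift}, $h$ lies in the image of a $G$-map
from a lattice $Y$ for which $Y^\#\otimes\rr B'$ is acyclic. Then
$\Hom_G(Y,B')$ maps onto $\Hom_G(Y,B'/\rr B')=Y^\#\otimes\Omega/\rr$. By
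Nakayama's lemma
$$\Hom_G(Y,B')\to\Hom_G(Y,\Omega[G])=Y^\#\otimes\Omega$$
is surjective. So $h$ lies in the image of $\phi$.\qed

\section{Spreading out}\label{spread}
Say that an adequate stack has \emph{noetherian cohomology} if it satisfies the
conclusion of Theorem \ref{mainstack}. By Corollary \ref{GLN} the stacks
$[\Spec B/\GL_N]$ do. The property descends along faithfully flat maps of base
rings, because finite generation of algebras and of modules does. Note also
that a finitely generated graded commutative algebra over a noetherian ring is
finite over its even part, and that this part is finitely generated.

In this section $\cX$ is adequate, $k=H^0(\cX,\cO)$, and $\p$ is a prime ideal
of $k$. We write $R=H^\even(\cX,\cO)$ and $H^*(\cF)=H^*(\cX,\cF)$.

\begin{Lemma}\label{local}
\begin{enumerate}
\item The stack $\cX\otimes_kk_\p$ has noetherian cohomology. In particular each
$H^i(\cF)_\p$ is a finite $k_\p$-module when $\cF$ is coherent.
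\item There is an $f\in k\setminus\p$ such that $\cX\otimes_k(k/\p)[1/f]$ has
noetherian cohomology.
\end{enumerate}
\end{Lemma}

\paragraph{Proof}
By flat base change, Proposition \ref{presentation} applies over the completion
of $k_\p$. Part 1 follows by descent. It also follows that the fiber of $\cX$
over the residue field of $\p$ has the form $[\Spec B/\GL_N]$. The algebra $B$,
the action and the isomorphism are of finite presentation. So they are defined
over some $(k/\p)[1/f]$ \cite[4.18]{LMB}.\qed

\medskip
Part 1 gives no bound on the degrees of generators as $\p$ varies. To get one,
we use the following notion.

\begin{Definition}
A graded $R$-module $H$ is \emph{finite along $\p$} if there are
$f\in k\setminus\p$, a finitely generated graded $k$-subalgebra $R'$ of $R$, and
a finitely generated graded $R'$-submodule $H'$ of $H$, such that $H'_\q=H_\q$
for all primes $\q\supseteq\p$ of $k$ with $f\notin\q$.
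\end{Definition}

One may enlarge $R'$ and replace $f$ by a multiple outside $\p$. As every such
$R'$ is noetherian, the modules that are finite along $\p$ form a class closed
under graded submodules, quotients and extensions.

\begin{Lemma}\label{along}
For every coherent sheaf $\cF$ the module $H^*(\cF)$ is finite along $\p$.
\end{Lemma}

\paragraph{Proof}
Let $a_1,\ldots,a_t$ generate $\p$. We treat the sheaves killed by
$a_1,\ldots,a_s$, by descending induction on $s$.

First let $\p\cF=0$, and put $\bar R=H^\even(\cX,\cO/\p\cO)$. With $f$ as in
\ref{local}(2), the algebra $\bar R[1/f]$ is finitely generated over $k[1/f]$,
and $H^*(\cF)[1/f]$ is a finite module over it. By \ref{local}(1), $\bar R_\p$
is finite over $R_\p$. So each of finitely many generators of $\bar R[1/f]$
satisfies a monic equation over $R_\p$. After changing $f$, these equations hold
in $\bar R[1/f]$ and have their coefficients in $R'[1/f]$, for some finitely
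generated graded subalgebra $R'$ of $R$. Then $H^*(\cF)[1/f]$ is finite over
$R'[1/f]$, as required.

Now let $s<t$ and put $a=a_{s+1}$, $H=H^*(\cF)$. Let $\cF'$ be the kernel of
$a$ on $\cF$. The inductive hypothesis applies to $\cF'$ and to $\cF/a\cF$.
Multiplication by $a$ on $H$ factors as
$$H\to H^*(a\cF)\to H.$$
The cokernel of the first map embeds into $H^{*+1}(\cF')$, and that of the
second into $H^*(\cF/a\cF)$. Hence $H/aH$ is finite along $\p$. Lifting
generators, we find $f$, $R'$ and a finitely generated graded $R'$-submodule
$H'$ of $H$ with $H_\q=H'_\q+aH_\q$ whenever $\q\supseteq\p$ and $f\notin\q$.
But $a\in\q$, and each graded piece of $H_\q$ is finite over $k_\q$ by
\ref{local}(1). Nakayama's lemma gives $H_\q=H'_\q$.\qed

\section{Proofs of the main results}

\paragraph{Proof of Theorem \ref{mainstack}}
By \ref{Alper}(2) we may replace $k$ by $H^0(\cX,\cO)$. Let $\cF$ be coherent.
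For each prime $\p$, Lemma \ref{along} provides $f$, $R'$ and $H'$. By
noetherian induction, finitely many of the sets $V(\p)\setminus V(f)$ cover
$\Spec k$. Let $R''$ be the algebra generated by the corresponding $R'$, and
$H''$ the $R''$-module generated by the corresponding $H'$. Then
$H''_\q=H^*(\cX,\cF)_\q$ for every prime $\q$ of $k$. So $H^*(\cX,\cF)=H''$ is
finite over a finitely generated subalgebra of $H^\even(\cX,\cO)$. This proves
the statement about modules, and $\cF=\cO$ gives the one about the algebra.\qed

\paragraph{Proof of Theorem \ref{main}}
If $G$ is power reductive, then $[\Spec A/G]$ is adequate. So Theorem
\ref{mainstack} gives (CFG) and the claim about $H^*(G,M)$. Clearly (CFG)
implies (FG).

The remaining implication is known, and we recall the reason. Assume (FG) and
let $J$ be a $G$-stable ideal in a $G$-algebra $A$. Applying (FG) to
$A\ltimes(A/J)$ shows that $(A/J)^G$ is finite, hence integral, over $A^G$.
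Integrality persists without finite generation of $A$, as any algebra with
$G$-action is the directed union of its finitely generated $G$-stable
subalgebras. By \cite[Proposition 10]{FvdK} this integrality property implies
power reductivity.\qed

\paragraph{Proof of Theorem \ref{mainSt}}
Apply Proposition \ref{acyclic} to the algebra $A\otimes\Z[G/U]$ and its module
$M\otimes\Z[G/U]$.\qed

\paragraph{Proof of Corollary \ref{mainres}}
Taking $M=A$ shows that 2 implies 1. Assume 1. Then the algebra
$H^*(G,A\otimes\Z[G/U])$ lives in finitely many degrees. By Theorem \ref{main}
so does its module $H^*(G,M\otimes\Z[G/U])$. So $M$ has good filtration
dimension at most $d$, for some $d\geq0$.

If $d=0$, then $M$ is good. Otherwise use Theorem \ref{mainSt} and the map
$\iota_n$ of \ref{iota} to embed $M$ into a good $AG$-module
$N_0=M\otimes S_n\otimes S_n$. The quotient has good filtration dimension at
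most $d-1$, and 2 follows by induction. Finally, $H^*(G,M)$ is the cohomology of
the finite complex $N_0^G\to\cdots\to N_d^G$ of noetherian $A^G$-modules.\qed

\end{document}
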